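# Ignition kernels and the emergence of a flame for the Arrhenius reaction-diffusion system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the combustion system with Arrhenius kinetics and fuel consumption for large activation energy. Its limit is the exponential reaction-diffusion equation, and formal asymptotics going back to Kapila and Dold predict how a blow-up point of this equation turns into a flame. We prove that a nondegenerate blow-up point produces a universal ignition kernel, in every dimension, for every Lewis number and without symmetry. For Lewis number one we also find the sharp law of motion of the flame, from the kernel up to the size of the vessel. The proofs rest on derivative estimates for the local time to ignition.

## 1 Introduction

The subject of this paper is the system

$$
\begin{cases}
u_t=\Delta u+f(u,z),\quad z_t=d\Delta z+f(u,z), & x\in\Omega,\ t>0,\\
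u=dz=0, & x\in\partial\Omega,\ t>0,\\
u=u_0,\quad z=z_0, & x\in\Omega,\ t=0,
\end{cases}\tag{1}
$$

where

$$
f(u,z)=\Big(1-\frac zb\Big)e^{k(u)},\qquad k(u)=\frac{u}{1+\epsilon u},\qquad b=\frac\beta\epsilon .
$$

Here $\Omega\subset\mathbb R^N$, $N\ge1$, is a smooth bounded domain. The data $u_0,z_0\in C(\overline\Omega)\cap C^\infty(\Omega)$ are nonnegative and vanish on $\partial\Omega$. The temperature is $1+\epsilon u$, the fuel fraction is $1-z/b$, and $1/\epsilon$ is the activation energy. The heat release $\beta>0$ and the inverse Lewis number $d\ge0$ are fixed, with $d=0$ describing a solid fuel. For small $\epsilon$ the solution is global, $u\ge0$ and $0\le z<b$.

Setting $\epsilon=0$ gives the Frank-Kamenetskii problem

$$
v_t=\Delta v+e^v\ \text{ in }\Omega,\qquad v=0\ \text{ on }\partial\Omega,\qquad v(\cdot,0)=u_0, \tag{2}
$$

whose solution may blow up at a finite time $T$.

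**Definition 1.1.** The solution $v$ has a *nondegenerate blow-up* at $(0,T)$, where $0\in\Omega$, if it stays bounded outside every neighborhood of the origin, $e^v\le K_0/(T-t)$ for some $K_0\ge1$, and

$$
\log(T-t)+v\big(\xi\sqrt{(T-t)|\log(T-t)|},t\big)\to-\log\big(1+|\xi|^2/4\big) \tag{3}
$$

as $t\to T$, locally uniformly in $\xi$.

The profile (3) was found formally by Dold [D1]. It was established by Herrero and Velázquez [HV] and by Bebernes and Bricher [BB], and Bressan [B] proved that it occurs for open sets of data. Every radially nonincreasing blow-up solution in a ball with $v_t\ge0$ has a nondegenerate blow-up, see [FM] and [C1]. This includes the classical explosion problem $u_0=z_0=0$ in a large ball.

These results concern the limit problem only. In (1) nothing blows up, and $e^u$ ceases to approximate $f$ when $u$ is of order $\epsilon^{-1/2}$, long before the fuel is consumed at $u\approx\beta/\epsilon$. The question is what the blow-up of $v$ means for (1). According to the formal theory of Kapila [K], Kassoy and Poland [KP] and Dold [D1, D2], the fuel first burns out in an exponentially small kernel, from which a flame emerges. To our knowledge this picture has not been proved, even for $N=d=1$.

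To state the results, put

$$
\kappa=\frac1{(1+\beta)^2},\qquad L=k(b)=\frac{b}{1+\beta},\qquad \phi=\kappa(b-z).
$$

Thus $\phi$ is the remaining fuel, measured in units of order $\epsilon$. The *ignition time* $T_\epsilon$ is the first time at which $\min_{\overline\Omega}\phi=1$, and $a_\epsilon$ is any point where this minimum is attained. Let $\Phi:\mathbb R\to(0,\infty)$ be the inverse function of $E_0(\phi)=\int_1^\phi y^{-1}e^y\,dy$.

**Theorem 1.** *Let $d\ge0$ and let $v$ have a nondegenerate blow-up at $(0,T)$. Then $(a_\epsilon,T_\epsilon)\to(0,T)$ as $\epsilon\to0$, and*

$$
h_\epsilon:=(u-z)(a_\epsilon,T_\epsilon)=\frac N2(d-1)\log\frac1\epsilon+O(1).
$$

*Put $\delta=b\,e^{-k(b+h_\epsilon)}$. At $x=a_\epsilon+\sqrt{L\delta}\,\xi$ and $t=T_\epsilon+\delta\sigma$, both $\phi$ and $\kappa(b+h_\epsilon-u)$ converge to*

$$
\Phi\big(|\xi|^2/4-\sigma\big),
$$

*locally uniformly for $(\xi,\sigma)\in\mathbb R^N\times\mathbb R$.*

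The kernel is therefore round, and its profile does not depend on the data, the domain or the Lewis number. The Lewis number shifts the burnt temperature by $h_\epsilon$ and changes the reaction time $\delta$ by a factor of order $\epsilon^{\kappa N(d-1)/2}$.

If $d=1$ and $z_0=u_0$, then $z=u$ and $\delta=be^{-L}$. In this case we can follow the flame through the whole vessel. For $\rho>0$ define

$$
Z=\log\Big(L+\frac{\rho^2}L\Big),\quad
\phi_*=\frac{Z}{1+\beta Z/L},\quad
p=\min\Big\{\frac\rho{2L},\frac{\phi_*}{\sqrt2}\Big\},\quad
\mathcal T(\rho)=p\rho-Lp^2. \tag{4}
$$

**Theorem 2.** *Assume in addition that $d=1$, $z_0=u_0$ and $\Omega$ is convex. For every compact $\mathcal K\subset\Omega$ and $\eta\in(0,1)$ there are $C,\epsilon_0>0$ with the following property. If $\epsilon<\epsilon_0$, $x\in\mathcal K$ and $\rho=|x-a_\epsilon|/\sqrt\delta\ge C\sqrt L$, then*

$$
\begin{aligned}
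\phi(x,t)&\ge1/\eta &&\text{for all } t\le T_\epsilon+(1-\eta)\,\delta\,\mathcal T(\rho),\\
\phi(x,t)&\le\eta &&\text{for all } t\ge T_\epsilon+(1+\eta)\,\delta\,\mathcal T(\rho).
\end{aligned}
$$

The range $\rho\le C\sqrt L$ is described by Theorem 1. Formula (4) contains a transition at $\rho\sim\sqrt2\,L\log L$. Before it, $\mathcal T=\rho^2/(4L)$ and each point ignites by itself. This is the spontaneous wave of Zeldovich [Z]. After it, the front is a deflagration with speed $\sqrt{2/\delta}/\phi_*$, where $\phi_*$ records the temperature left behind by the thermal runaway. At distances of order one this becomes the Zeldovich–Frank-Kamenetskii speed $\sqrt{2/\delta}\,(1+\beta)/L$.

Let us compare with earlier rigorous work. Comparison results between (1) and (2) can be found in [BE]. The recent sharp profile estimates [S, C1, C2] treat radial solutions of a scalar equation with a fixed nonlinearity, up to the blow-up time. The large activation energy limit has been studied extensively for flames that are already formed, see for instance [BNS, F]. The closest work on the onset of complete blow-up is the study of the thermal avalanche by Quirós, Rossi and Vázquez [QRV], who treat truncations of $u^p$. We do not treat degenerate blow-up, nor the deflagration for $d\ne1$, where the comparison principle fails.

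Our main unknown is the time $\Theta(x,t)$ that the point $x$ would need to ignite without diffusion. For scalar equations this change of variable is well known, see [FI, C2]. High derivatives decay in self-similar scaling, a fact used for example in [HNW]. We turn this into pointwise bounds with weights depending on $\Theta$ itself, which apply to both equations whatever $d$ is. The bounds are then integrated along the lines $x=\text{const}$. The idea of carrying information from the self-similar region along these lines comes from the study of final time profiles [HV, P].

Section 2 contains the derivative estimates. In Section 3 we apply them to (2) and find the Hessian of $e^{-v}$ near the blow-up point. In Section 4 we show that this information persists for (1) until ignition, and prove Theorem 1. Theorem 2 is proved in the last section.

## 2 Derivative estimates

We write $U=(u,z)$ and $h=u-z$. Constants $C,c>0$ do not depend on $\epsilon$, and matrices carry the operator norm. From now on $v$ is as in Definition 1.1. Let $w$ solve $w_t=d\Delta w+e^v$ with the initial and boundary data of $z$.

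We use three standard facts.

* If $U$ is bounded in $\mathcal O\times[0,t')$, with $\mathcal O\subset\Omega$ open and $t'\le T+1$, then its space derivatives are bounded on compact subsets of $\mathcal O$, uniformly in $\epsilon$ and $t'$. For $d=0$ one alternates interior estimates for $u$ with Gronwall's inequality for $z$. The same holds for $(v,w)$.
* For $t_0<T$ we have $U\to(v,w)$ uniformly in $\overline\Omega\times[0,t_0]$, and with all space derivatives on compact subsets of $\Omega$.
* The function $w$ is bounded away from the origin. Indeed, its source is bounded there and $0\le w\le C(1+|\log(T-t)|)$, so for $d>0$ the local $L^1$–$L^\infty$ estimate applies.

We begin by constructing the time to ignition. Put $m=1/(b-z)$ and

$$
\mathcal D=\{(u,z):u\ge0,\ 0\le z\le b-M,\ |u-z|\le b/4\}.
$$

**Proposition 2.1.** *There is a constant $M\ge3+1/\kappa$ such that, for small $\epsilon$, there is a smooth function $F=e^{-G}$ on $\mathcal D$ with*

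$$
F_u+F_z=-\frac1f,\qquad \frac12\le fF\le C,\qquad |f_u|+|f_z|\le\frac{11}{10F},\qquad |\partial^\alpha f|\le\frac{C_\alpha}F, \tag{5}
$$

$$
|G_u-k'(u)|+|G_z|\le Cm,\qquad |\partial^\alpha G|\le C_\alpha m\quad(|\alpha|\ge2), \tag{6}
$$

$$
u\le CG\quad\text{and}\quad m\le C\epsilon G\qquad\text{wherever }G\ge1. \tag{7}
$$

*Moreover, $G\to u$ in $C^\infty$ on bounded sets as $\epsilon\to0$.*

*Proof.* Let $\tilde k(u)=\epsilon^{-1}k_1(\epsilon u)$, where $k_1$ is a fixed smooth function with $k_1'>0$, equal to $y/(1+y)$ on $[0,2\beta]$ and affine for large $y$. Let $\psi$ be smooth and nondecreasing, with $\psi(y)=y$ for $y\ge1$ and $\psi(y)=1/2$ for $y\le0$. The function $\tilde f=b^{-1}\psi(b-z)e^{\tilde k(u)}$ equals $f$ on $\mathcal D$. Define

$$
F(u,z)=\int_0^\infty\frac{d\zeta}{\tilde f(u+\zeta,z+\zeta)} .
$$

Then $F_u+F_z=-1/f$, and $J=fF=\int_0^\infty e^{-R}d\zeta$ with

$$
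R=\tilde k(u+\zeta)-\tilde k(u)+\log\psi(b-z-\zeta)-\log(b-z).
$$

We have $\epsilon\le\beta m$ and $1/\psi(b-z-\zeta)\le2m(1+\zeta)$. Hence $e^{-R}\le2(1+\zeta)e^{-c\zeta}$ and $|R-k'(u)\zeta|\le Cm(1+\zeta)^2$. Also, every derivative of $R$ in $(u,z)$ is $O(m(1+\zeta))$. It follows that

$$
J=1/k'(u)+O(m),\qquad \partial^\alpha J=O(m)\quad(|\alpha|\ge1),
$$

with constants independent of $M$. Since $G=\log f-\log J$ and $F(|f_u|+|f_z|)=J(k'+m)$, we obtain (5) and (6) for large $M$, and also the last assertion.

If $z\le b/2$, then $G=k(u)+O(1)$ and $m\le2/b$. If $z\ge b/2$, then $u\ge b/4$, so $G\ge k(b/4)-\log b-C\ge cb$. In both cases (7) follows. ∎

Where $U\in\mathcal D$ we set $\Theta=F(U)$ and $\ell=G(U)=-\log\Theta$. By (5),

$$
\Theta_t+1=F_u\Delta u+dF_z\Delta z,\qquad h_t=\Delta u-d\Delta z. \tag{8}
$$

The first equation can also be written as

$$
\Theta_t=\Delta\Theta-1-\frac{|\nabla\Theta|^2}\Theta-\Theta\mathcal S,\qquad
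\mathcal S=(d-1)G_z\Delta z-\sum_iD^2G(\partial_iU,\partial_iU). \tag{9}
$$

We shall work in cylinders $Q=\overline B_r\times[t_*,t_1]$ in which

$$
\ell\ge10,\qquad |\Theta_t+1|+|D^2\Theta|+|\nabla\Theta|^2/\Theta\le\eta_0. \tag{10}
$$

For constants $\mu\ge0$ and $\Lambda\ge1$, introduce the weights

$$
\lambda=\mu+\Lambda/\ell,\qquad \omega=\lambda/\Theta .
$$

As a function of $\Theta\le e^{-10}$, the weight $\omega$ satisfies

$$
\tfrac9{10}\le-\Theta\omega'/\omega\le1,\qquad \Theta^2|\omega''|\le C\omega,\qquad \omega\ge\tfrac14\Theta^{-9/10}. \tag{11}
$$

We can therefore fix $\eta_0=\eta_0(N,d)\le1/2$ so small that (10) implies

$$
(\partial_t-d'\Delta)\,\omega^{j/2}\ge\frac{2j}5\,\frac{\omega^{j/2}}\Theta\qquad\text{for }d'\in\{1,d\},\ 1\le j\le6. \tag{12}
$$

The next proposition shows that certain derivatives of $\Theta$ and $h$ are smaller, by a factor $\lambda$, than scaling suggests.

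**Proposition 2.2.** *Assume that $U\in\mathcal D$, (10) and $|\nabla U|^2+|D^2U|\le\omega$ hold in $Q$. Assume also that $|D^jU|\le K$ for $1\le j\le6$ on the parabolic boundary of $Q$. Then, in $Q$,*

$$
|D^jU|\le C\omega^{j/2}\qquad(1\le j\le6), \tag{13}
$$

$$
\Theta^{-1}|D^j(\Theta_t+1)|+|D^jh_t|\le C\omega^{1+j/2}\qquad(0\le j\le4), \tag{14}
$$

$$
|D^j\Theta|\le C\lambda\,\Theta\,\omega^{j/2}\quad(j=3,4),\qquad |D^jh|\le C\lambda\,\omega^{j/2}\quad(j=1,2), \tag{15}
$$

*where $C=C(K,N,d,\beta)$. The same is true for $U=v$ and $\Theta=e^{-v}$, with the statements about $h$ omitted.*

*Proof.* We prove (13) by induction on $j\ge3$. For $|\alpha|=j$, the chain rule and (5) give

$$
|\partial_x^\alpha[f(U)]|\le\frac{11}{10\Theta}\max\{|\partial^\alpha u|,|\partial^\alpha z|\}+C\frac{\omega^{j/2}}\Theta .
$$

For large $C_1$, the four functions $\pm\partial^\alpha u$, $\pm\partial^\alpha z$ are below $C_1\omega^{j/2}$ on the parabolic boundary. At a first point of contact, (12) would give $\frac65C_1\le\frac{11}{10}C_1+C$. This is false for large $C_1$, which proves (13).

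Estimate (14) follows from (8) and (13), because $|\partial^\alpha F|\le C_\alpha F$.

Finally, we integrate (14) in time at fixed $x$. Since $\Theta_t\le-1/2$, (11) yields

$$
\int_{t_*}^t\Theta\,\omega^{1+j/2}dt'\le C\Theta^2\omega^{1+j/2}\quad(j=3,4),\qquad
\int_{t_*}^t\omega^{1+j/2}dt'\le C\Theta\,\omega^{1+j/2}\quad(j=1,2). \tag{16}
$$

The right-hand sides are evaluated at time $t$. By (11) they are bounded below, so they absorb the values at $t_*$. This proves (15). ∎

## 3 The limit problem near the blow-up point

In this section $\Theta=e^{-v}$ and $\ell=v$. We put

$$
q(x)=\frac{|x|^2}{8|\log|x||},\qquad \mathcal E=\Theta\,(|\nabla v|^2+|D^2v|).
$$

Note that $\mathcal E$ is comparable to $|\nabla\Theta|^2/\Theta+|D^2\Theta|$.

We first extend (3) to a full neighborhood of the singularity. Results of this kind are in [HV] and [P, Section 4]. We include a proof of the form we need.

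**Proposition 3.1.** *As $(x,t)\to(0,T)$, we have $\Theta=(1+o(1))(T-t+q(x))$ and $\mathcal E\to0$.*

*Proof.* Let $(x_n,t_n)\to(0,T)$ and $\theta_n=T-t_n+q(x_n)$. We may assume that $q(x_n)/\theta_n\to\alpha\in[0,1]$. Then $|x_n|^2/(4\theta_n|\log\theta_n|)\to\alpha$, and (3) gives

$$
v_n(y,\sigma):=v(x_n+\sqrt{\theta_n}\,y,\,T+\theta_n\sigma)+\log\theta_n\to-\log(\alpha-\sigma)
$$

locally uniformly in $\mathbb R^N\times(-\infty,0)$. The point $(x_n,t_n)$ corresponds to $(0,\sigma_n)$ with $\sigma_n\to\alpha-1$. If $\alpha<1$, the claim follows from interior estimates. If $\alpha=1$, it follows in the same way once $v_n$ is shown to be bounded in $B_1\times[-1,0)$.

By (3), $v_n(y,-1)\ge-C$ for $|y|^2\le|\log\theta_n|$, and $v_n\ge\log\theta_n$ everywhere. Since $v_n$ is supercaloric, $v_n\ge-C-|y|^2-2N(\sigma+1)$ in that ball.

For the upper bound let $\mathcal P=\{-1\le\sigma<0,\ |y|\le1+|\sigma|^{1/4}\}$. Suppose that

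$$
e^{v_n}\le2|\sigma'|^{-1/2}\quad\text{in }\mathcal P\cap\{\sigma'\le\sigma\}. \tag{17}
$$

With $\Gamma$ the heat kernel, comparison gives

$$
v_n(y,\sigma)\le\log K_0+\int_{-1}^\sigma\!\int\Gamma(y-y',\sigma-\sigma')\,e^{v_n(y',\sigma')}\,dy'd\sigma',
$$

where $y'$ runs over the rescaled domain. Let $(y,\sigma)\in\mathcal P$. The part of the integral over $\mathcal P$ is at most $4$. Since $e^{v_n}\le K_0/|\sigma'|$, the part with $\sigma'\ge2\sigma$ is at most $K_0\log2$. In the remaining part $|y-y'|\ge c|\sigma'|^{1/4}$, and by Chebyshev's inequality $\Gamma$ has mass at most $C|\sigma'|^{1/2}$ there. Thus $v_n(y,\sigma)\le C_1=C_1(K_0,N)$.

Choose $\sigma_0\in(-1,0)$ with $e^{C_1}<2|\sigma_0|^{-1/2}$. For large $n$, (17) holds strictly up to $\sigma_0$, by the convergence of $v_n$. By continuity it then holds up to $\sigma=0$, and so $v_n\le C_1$ in $\mathcal P$. ∎

We record a consequence. Let $(x_n,t_n)\to(0,T)$, and now let $\theta_n,\ell_n$ denote the values of $\Theta,\ell$ at these points. Along a subsequence, for some $|\xi_0|\le2$,

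$$
\theta_n^{-1}\Theta\big(x_n+\sqrt{\theta_n\ell_n}\,\xi,t_n\big)\to1+\tfrac12\xi_0\cdot\xi+\tfrac14|\xi|^2 \tag{18}
$$

uniformly for $|\xi|\le1$. The limit lies between $1/4$ and $9/4$.

**Proposition 3.2.** *As $(x,t)\to(0,T)$, we have $\mathcal E=O(1/\ell)$ and $2\ell D^2\Theta\to I$.*

*Proof.* Since $\Theta_t+1=-\Theta\Delta v$, Proposition 3.1 shows that (10) holds in some $Q=\overline B_r\times[t_*,T)$. Suppose that $\ell\mathcal E$ is unbounded in $Q$. Then $\mu_n=\sup_Q(\mathcal E-n/\ell)$ is positive for every $n$, and Proposition 2.2 applies with $\lambda=\mu_n+n/\ell$. Its constant is independent of $n$.

Choose $(x_n,t_n)\in Q$ where $\mathcal E\ge\lambda/2$, and let $\lambda_n$ be the value of $\lambda$ there. As $\mathcal E$ is bounded, $\ell_n\to\infty$. Hence $(x_n,t_n)\to(0,T)$, and $\lambda_n\to0$ by Proposition 3.1. Also $\lambda_n\ell_n\ge n$.

Let $\varrho=\min\{\ell_n^{1/2},\lambda_n^{-5/6}\}$. On the ball of radius $\varrho\sqrt{\theta_n}$ about $x_n$, (18) and (15) give

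$$
0<\Theta\le3\theta_n,\qquad |D^3\Theta|\le C\lambda_n^{5/2}\theta_n^{-1/2}\le C\varrho^{-3}\theta_n^{-1/2}.
$$

Interpolation on this ball yields

$$
\lambda_n/2\le\mathcal E(x_n,t_n)\le C\varrho^{-2}\le C(\ell_n^{-1}+\lambda_n^{5/3})=o(\lambda_n),
$$

a contradiction. Thus $\mathcal E\le C/\ell$.

We may now use (15) with $\mu=0$. It shows that the third derivatives of the left-hand side of (18) are $O(1/\ell_n)$. So (18) holds in $C^2$, which is the second assertion. ∎

## 4 The ignition kernel

We return to (1). Fix $\ell_*\ge\max\{10,\,2(N+30)/\eta_0\}$. By Proposition 3.2 we can choose $r$ and $t_*$, with $\overline B_{2r}\subset\Omega$, so that in $\overline B_r\times[t_*,T)$ the function $e^{-v}$ satisfies (10) with $\eta_0/2$, and

$$
v\ge\ell_*+1,\qquad |2vD^2e^{-v}-I|\le\tfrac18,\qquad |D^jv|+|D^jw|\le K(ve^{-v})^{-j/2}\quad(j=1,2) \tag{19}
$$

for some $K$. The bound for $w$ follows from the one for $v$, by (12) and the maximum principle.

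The following proposition carries this information through the explosion, until the fuel is almost exhausted.

**Proposition 4.1.** *For small $\epsilon$ there is a first time $t_1$ at which $\max z=b-M$, and $t_1\to T$. The solution is bounded in $(\overline\Omega\setminus B_{r/2})\times[0,t_1]$, uniformly in $\epsilon$. In $\overline B_r\times[t_*,t_1]$ we have $U\in\mathcal D$ and $|h|\le C\log\ell$, and (10), (13)–(15) hold with $\lambda=\Lambda/\ell$ for a fixed $\Lambda$. At time $t_1$,*

$$
|2\ell D^2\Theta-I|\le\min\Big\{\frac12,\,C\frac{\log\ell}\ell\Big\}\quad\text{in }\overline B_r, \tag{20}
$$

*the minimum point $a_1$ of $\Theta$ tends to $0$, and*

$$
h(a_1,t_1)=\tfrac N2(d-1)\log\ell(a_1,t_1)+O(1). \tag{21}
$$

*Proof.* We take $t_0<T$ close to $T$ and then $\epsilon$ small. In Steps 1–4 the constants $C$ do not depend on $t_0$. Let $\tau_0=\min_{\overline B_r}\Theta(\cdot,t_0)$ and $s_0=-\log\tau_0$. By Proposition 3.1, $\tau_0\le2(T-t_0)$, and the minimum point is as close to $0$ as we wish.

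Let $[t_0,t_1)$ be the maximal interval on which $\Theta(\cdot,t)$ has a critical point $a(t)\in B_{r/2}$ and, in $\overline B_r$,

$$
\begin{gathered}
z<b-M,\qquad |h|<b/4,\qquad \ell>\ell_*,\\
|2\ell D^2\Theta-I|<\tfrac12,\qquad |D^jh|<2K(\Theta\ell)^{-j/2}\quad(j=1,2).
\end{gathered}\tag{22}
$$

By (19), these conditions hold at $t_0$, even with $1/7$ and $3K/2$ in place of $1/2$ and $2K$. We show that only the first inequality can fail at $t_1$.

*Step 1. The hypotheses of Proposition 2.2.* Along a ray from $a(t)$ with direction $e$, the function $\Theta$ is increasing, and $|D^2\Theta\,e|\le3\,\partial_e^2\Theta$. Therefore

$$
|\nabla\Theta|^2\le9(\partial_e\Theta)^2\le14\,\Theta/\ell .
$$

So $|\nabla\ell|^2+|D^2\ell|\le C/(\Theta\ell)$. We have $\nabla\ell=(G_u+G_z)\nabla z+G_u\nabla h$, where $G_u+G_z=1/(fF)\ge c$. This identity and its derivative give

$$
|\nabla U|^2+|D^2U|\le\Lambda/(\Theta\ell)
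$$

with $\Lambda$ independent of $t_0$. By (6) and (7), $|\Theta\mathcal S|\le Cm/\ell\le C\epsilon$. Hence (9) and the choice of $\ell_*$ imply (10). On $[t_*,t_0]$ the same bounds follow from the convergence to $(v,w)$.

In particular $-3/2\le\Theta_t\le-1/2$. So $\ell$ increases in time, and $t_1-t_0\le2\tau_0$.

On $|x|=r/2$ we have $\Theta\ge c$ at time $t_0$, and thus $\Theta\ge c/2$ until $t_1$. So $U_t$ and $U$ are bounded on this sphere. Outside $B_{r/2}$ we use $f\le e^u$ and compare with the ordinary differential equation on the short interval $[t_0,t_1]$. This bounds $u$, and then $z$. Interior estimates now bound all derivatives on $\partial B_r$. Hence (13)–(15) hold with $\lambda=\Lambda/\ell$.

*Step 2. The function $h$.* From $|h_t|\le C/(\Theta\ell)$ we get $|h|\le C\log\ell\le C\log b$. For $j=1,2$, use (14) together with either (16) or the bound $t-t_0\le2\tau_0$. This gives

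$$
|D^jh(x,t)-D^jh(x,t_0)|\le C\min\{\Theta,\tau_0\}(\Theta\ell)^{-1-j/2}\le Cs_0^{-1}(\Theta\ell)^{-j/2}.
$$

Since $\Theta\ell$ decreases in time, both conditions on $h$ in (22) are improved.

*Step 3. The minimum point.* Let $\tau$, $s$ and $A$ be the values of $\Theta$, $\ell$ and $D^2\Theta$ at $(a(t),t)$. By (14),

$$
\dot\tau=-1+O(1/s),\qquad |\dot a|=|A^{-1}\nabla\Theta_t|\le C(\tau s)^{-1/2}.
$$

Thus $|a(t)-a(t_0)|\le C\sqrt{\tau_0}$, and $a(t)$ stays in $B_{r/4}$.

Differentiate (9) twice and use $\nabla\Theta=0$. By (15), the terms $D^2\Delta\Theta$ and $D^3\Theta\,\dot a$ are $O(s^{-3}\tau^{-1})$. By (6) and (13), $D^2(\Theta\mathcal S)=O(ms^{-2}\tau^{-1})$. Consequently

$$
\dot A=-\frac2\tau A^2+O\Big(\frac{s^{-1}+m}{s^2\tau}\Big),\qquad\text{so that}\qquad \frac{d}{ds}A^{-1}=2I+O(s^{-1}+m).
$$

For large $s_0$ we have $\frac d{dt}z(a(t),t)=f+O(1/(\tau s))\ge c/\tau$. With (7) this gives $\int_{s_0}^sm\,ds'\le C\log(bm)\le C\log s$. Therefore

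$$
A^{-1}-2sI=A^{-1}(t_0)-2s_0I+O(\log s). \tag{23}
$$

Since $|2s_0A(t_0)-I|\le1/7$, it follows that $|2sA-I|\le1/4$.

*Step 4. The other points.* Fix $(x,t)$, and write $\theta=\Theta(x,t)$ and $\ell=-\log\theta$.

Suppose first that $\theta\le\tau_0$. Choose $t'\in[t_0,t]$ with $\tau(t')=\theta$. Then $t-t'\le2\theta$, and $\theta\le\Theta(x,\cdot)\le4\theta$ on $[t',t]$. Since $D^2\Theta(\cdot,t')\ge I/(4\ell)$, we have $|x-a(t')|\le C\sqrt{\theta\ell}$. Join $(a(t'),t')$ to $(x,t')$, and then to $(x,t)$, by segments. On the first one $|D^3\Theta|\le C\ell^{-5/2}\theta^{-1/2}$, and on the second one $|D^2\Theta_t|\le C\ell^{-2}\theta^{-1}$. Hence

$$
D^2\Theta(x,t)=A(t')+O(\ell^{-2}),\qquad s(t')=\ell. \tag{24}
$$

If $\theta>\tau_0$, then between $t_0$ and $t$ the Hessian at $x$ changes by at most $C\tau_0/(\theta\ell^2)\le C/(s_0\ell)$. The value of $\ell$ changes by at most $3\tau_0/\theta\le3\ell/s_0$.

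In both cases $|2\ell D^2\Theta-I|\le1/4+C/s_0$.

We conclude that $t_1$ is the first time at which $\max z=b-M$. In particular $t_1$ and $a_1=a(t_1)$ do not depend on $t_0$. Since $t_0$ may be taken arbitrarily close to $T$, we get $(a_1,t_1)\to(0,T)$. We now fix $t_0$. Then (20) follows from (23) and (24), because $\ell$ is bounded where $\theta>\tau_0$.

*Step 5. Proof of (21).* By (8) and (15),

$$
\frac d{dt}h(a(t),t)=(1-d)\Delta u+d\Delta h+\nabla h\cdot\dot a=(1-d)\Delta u+O(s^{-2}\tau^{-1}).
$$

By (6) and (7), $G_u-1$, $G_z$ and $D^2G$ are $O(\epsilon s)$. So $\Delta u=\Delta\ell+O(\epsilon/\tau)$, where $\Delta\ell=-\operatorname{tr}A/\tau$. Using (23) we obtain

$$
\frac{dh}{ds}=\frac{N(d-1)}{2s}+O\Big(\frac{\log s}{s^2}+\epsilon\Big).
$$

As $s\le C/\epsilon$, integration gives (21). ∎

*Proof of Theorem 1.* Put $\tau_1=\Theta(a_1,t_1)$, $h_1=h(a_1,t_1)$ and $\delta_1=be^{-k(b+h_1)}$. We first describe the solution at time $t_1$.

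Since $|h|\le C\log L$, we have $\ell\le L+C\log L$ in $B_r$. At a point $x_1$ where $z=b-M$, we have $\ell\ge L-C\log L$. The convex set $\Sigma=\{x\in B_r:\Theta(x,t_1)\le e^{2\sqrt L}\tau_1\}$ therefore contains $x_1$, and $\ell=(1+o(1))L$ on $\Sigma$. By (20),

$$
\Theta(x,t_1)=\tau_1+(1+o(1))\frac{|x-a_1|^2}{4L}\quad\text{in }\Sigma. \tag{25}
$$

By (15), $|\nabla h|\le CL^{-1}(L\tau_1+|x-a_1|^2)^{-1/2}$ in $\Sigma$. Integrating along rays gives $h=h_1+O(L^{-1/2})$ in $\Sigma$.

Next we use the identity

$$
\kappa\delta_1f=\phi\exp\big(k(b+h-\phi/\kappa)-k(b+h_1)\big). \tag{26}
$$

When $h=h_1+o(1)$, the right-hand side is at most $C\phi e^{-c\phi}$, and it equals $(1+o(1))\phi e^{-\phi}$ for bounded $\phi$. Since $fF$ is comparable to $1$, evaluating at $a_1$ and $x_1$ shows that $c\delta_1\le\tau_1\le C\delta_1$. It also follows that $\phi$ is bounded wherever $\Theta/\delta_1$ is bounded.

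Write $x=a_1+\sqrt{L\delta_1}\,\xi$ with $\xi$ bounded. Then $\Theta=(1+o(1))F(z+h_1,z)$, and $\frac d{d\phi}F(z+h_1,z)=1/(\kappa f)$. So (25) and (26) give

$$
E_0(\phi(x,t_1))=e_\epsilon+|\xi|^2/4+o(1),\qquad e_\epsilon:=E_0(\phi(a_1,t_1))\in[c,C]. \tag{27}
$$

Fix a large $S>\sup e_\epsilon$. We claim that

$$
|\nabla U|^2+|D^2U|\le \frac{C_S}{L\delta_1}\qquad\text{in }\overline B_r,\quad |t-t_1|\le S\delta_1. \tag{28}
$$

For $t\le t_1$ this follows from (13). For $t\ge t_1$, let $\overline U=(\bar u,\bar z)$ solve $\bar u_t=\bar z_t=f(\overline U)$ with $\overline U(\cdot,t_1)=U(\cdot,t_1)$. Within distance $1$ of $\overline U$, the function $f$ and its first two derivatives are bounded by $Cb^{-1}(1+b-\bar z)e^{k(\bar u)}$. This is at most $C/\delta_1$, as we see by considering two cases, with $S'=S'(S)$ large.

* If $\Theta(x,t_1)\ge S'\delta_1$, then $f\le C/(S'\delta_1)$ within distance $1$ of $U(x,t_1)$. So $\overline U$ moves by at most $1$, and the bound follows.
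* If $\Theta(x,t_1)\le S'\delta_1$, then $\bar u-\bar z=h_1+o(1)$, and the bound follows as in (26).

As long as $|U-\overline U|\le1$ in $\overline B_r$, the solution is bounded on $|x|=r/2$. As in Step 1 above, it is then bounded outside $B_{r/2}$, and its derivatives are bounded on $\partial B_r$. The maximum principle, applied to the equations for $\nabla U$ and then for $D^2U$, gives (28). Gronwall's inequality then gives $|U-\overline U|\le C_S/L$. So the claim holds on the whole interval.

For bounded $\xi$, (8), (26) and (28) show that $h=h_1+o(1)$ and $\delta_1\phi_t=-\phi e^{-\phi}+o(1)$. Together with (27),

$$
E_0(\phi(x,t))=e_\epsilon+\frac{|\xi|^2}4-\frac{t-t_1}{\delta_1}+o(1).
$$

At the points of the first case above, and outside $B_r$, we have $\phi\ge\kappa(M-2)>1$ until time $t_1+S\delta_1$. Hence

$$
T_\epsilon=t_1+(e_\epsilon+o(1))\delta_1,\qquad a_\epsilon=a_1+o(\sqrt{L\delta_1}). \tag{29}
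$$

It follows that $h_\epsilon=h_1+o(1)$ and $\delta=(1+o(1))\delta_1$. As $S$ is arbitrary, this and (21) prove the theorem. ∎

## 5 Propagation of the flame

In this section $d=1$ and $z=u$. We use the variables $y=(x-a_1)/\sqrt\delta\in\Omega_\epsilon$ and $\sigma=(t-t_1)/\delta$. With $\nu=\beta/L$, the equation becomes

$$
\phi_\sigma=\Delta\phi-g(\phi),\qquad g(\phi)=\phi e^{-X(\phi)},\qquad X(\phi)=\frac\phi{1-\nu\phi}. \tag{30}
$$

On $[0,1/\nu)$ the function $X$ is convex, and $X(\phi_*)=Z$. We have $g\le\phi e^{-\phi}$, $g+|g'|\le Ce^{-\phi/2}$ and $g'\le1$. Moreover $g'\le0$ for $\phi\ge1$.

The function $E(\phi)=\int_1^\phi dy/g(y)$ maps $(0,1/\nu)$ onto $\mathbb R$, and $E\le e^X$. The function $V=E(\phi)$ solves

$$
V_\sigma=\Delta V+g'(\phi)|\nabla V|^2-1. \tag{31}
$$

In particular, nonnegative solutions of the heat equation are supersolutions of (31).

At $\sigma=0$ we have $V=V(0,0)+(\Theta-\tau_1)/\delta$, with $0\le V(0,0)\le C$. By (20), $(1-o(1))I/(2L)\le D^2\Theta\le I$ in $B_r$, while $c\le\Theta\le C$ outside $B_r$. With $\Xi=e^{\sqrt L/2}$, these facts and (25) give

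$$
\begin{gathered}
(1-o(1))\frac{|y|^2}{4L}\le V(y,0)\le C_0(1+|y|^2)\quad\text{in }\overline\Omega_\epsilon,\\
V(y,0)\le C_0+(1+o(1))\frac{|y|^2}{4L}\quad\text{for }|y|\le\Xi^2.
\end{gathered}\tag{32}
$$

The boundary values of $V$ do not depend on time.

Define $\bar\rho$ by $Z(\bar\rho)=L$. For small $\epsilon$ it exceeds the diameter of $\Omega_\epsilon$. In the next two propositions $\eta\in(0,1)$ is fixed, $\epsilon\to0$ along a sequence, and $\rho=\rho_\epsilon\le\bar\rho$ satisfies $\rho/\sqrt L\to\infty$. The quantities in (4) then satisfy

$$
Lp^2\to\infty,\qquad 2Lp\le\rho,\qquad p\le L,\qquad \phi_*\to\infty,\qquad p\rho/2\le\mathcal T\le p\rho .
$$

We denote by $\gamma>0$ a small number depending on $\eta$ and $\beta$. Constants may depend on it.

**Proposition 5.1.** *We have $\phi\to\infty$ uniformly for $|y|=\rho$ and $0\le\sigma\le(1-\eta)\mathcal T(\rho)$.*

*Proof.* We construct a planar subsolution with speed $c_1=1/p_1$, where $p_1=(1-4\gamma)p$. Choose $\phi_1=\gamma p+C$ so that $p^2(g+|g'|)\le\gamma^3/100$ for $\phi\ge\phi_1$. Put

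$$
\phi_2=\phi_1+1+\frac{\sqrt2\,p_1}{1-\gamma}\le C+(1-2\gamma)\sqrt2\,p\le(1-\gamma)\phi_*.
$$

If $p\le1$, then $E(\phi_2)\le C$. If $p>1$, then $\rho\ge2L$ and $E(\phi_2)\le e^{(1-\gamma)Z}\le(2\rho^2/L)^{1-\gamma}$. In both cases

$$
E(\phi_2)=o(\rho^2/L). \tag{33}
$$

Let $\vartheta(y)=\int_0^y\min\{y'_+,1\}\,dy'$ and $H(\phi)=\int_0^\phi g\le1$. Define

$$
P=\min\{\sqrt{2H},P_1\},\qquad P_1(\phi)=(1+\gamma)p_1g(\phi)+(1-\gamma)c_1\vartheta(\phi_2-\phi).
$$

We claim that $P(P'+c_1)\ge g$ almost everywhere. This is clear where $P=\sqrt{2H}$. That case includes $\phi\le\phi_1$, because $P_1>\sqrt2$ there. For $\phi\ge\phi_1$ we have

$$
P_1'+c_1\ge c_1\big(1-(1-\gamma)\vartheta'-\gamma^3/50\big).
$$

If $\vartheta'\le\gamma/4$, it follows that $P_1(P_1'+c_1)\ge(1+\gamma)(1-\gamma/2)g\ge g$. If $\vartheta'\ge\gamma/4$, then $\vartheta\ge\gamma^2/32$, and $P_1(P_1'+c_1)\ge(1-\gamma)c_1^2\gamma^3/64\ge g$. This proves the claim.

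Let $\Psi'=P(\Psi)$ with $\Psi(0)=1$. We have $P\le\phi$, and $P\le(1+\gamma)p_1g$ for $\phi\ge\phi_2$. So $\Psi$ is defined on $\mathbb R$, and

$$
\Psi''+c_1\Psi'\ge g(\Psi)\ \text{ a.e.},\qquad E(\Psi(\zeta))\le E(\phi_2)+(1-\gamma)p\zeta\quad(\zeta\ge0).
$$

For a unit vector $e$ and $\rho_0=Lp+\gamma\rho$, the function $\Psi(e\cdot y-\rho_0-c_1\sigma)$ is thus a subsolution of (30).

It lies below $\phi$ at $\sigma=0$. Where $\zeta=e\cdot y-\rho_0\le0$, this holds because $\phi\ge1$. Where $\zeta\ge0$, it follows from (32), (33) and

$$
\frac{|y|^2}{4L}\ge\frac{(Lp+\zeta)^2+\gamma^2\rho^2}{4L}\ge p\zeta+\frac{\gamma^2\rho^2}{4L}.
$$

The subsolution decreases in time, so the ordering holds on the boundary as well. By comparison, for $\sigma\le(1-\eta)\mathcal T$ and $\gamma\le\eta/8$,

$$
\phi(\rho e,\sigma)\ge\Psi\Big((\rho-Lp)\Big(1-\frac{1-\eta}{1-4\gamma}\Big)-\gamma\rho\Big)\ge\Psi(\eta\rho/8).
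$$

On each fixed interval $[1,K]$ we have $P\ge c_K\min\{1,p\}$. Since $\rho\min\{1,p\}\to\infty$, the right-hand side tends to infinity. ∎

**Proposition 5.2.** *Let $\bar y=\bar y_\epsilon$ correspond to a point of $\mathcal K$, with $|\bar y|\le\rho$. Then, for small $\epsilon$, $\phi(\bar y,\sigma)\le\eta$ at $\sigma=(1+\eta)\mathcal T(\rho)$. If $\rho=\bar\rho$, this also holds at all later times.*

*Proof.* Fix $\phi_0\in(0,\eta]$ with $\int_{\phi_0}^\infty ye^{-y}dy>1-\gamma$, and a constant $S$ with $E(\phi_0)\ge-S$. The function

$$
\chi=e^{\sigma-\Xi}\sum_i\cosh y_i
$$

solves the heat equation. It exceeds $C_0(1+|y|^2)+S+1$ for $|y|\ge\Xi^2$ and $\sigma\ge0$, in particular on $\partial\Omega_\epsilon$. Both $\chi$ and $\nabla\chi$ are $o(1)$ for $|y|,\sigma\le\Xi/4$.

*Step 1. The spontaneous wave.* Let $\rho_1=2Lp$ and $(1+5\gamma)Lp^2\le\sigma_1\le\Xi/4$. For $0\le\sigma\le\sigma_1$ put

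$$
\overline V=(1-\gamma)(\sigma_1-\sigma)-S-1+\frac{(|y|-\rho_1)_+^2}{\gamma L}+\chi .
$$

Since $|y|^2\le(1+\gamma)\rho_1^2+(1+1/\gamma)(|y|-\rho_1)_+^2$, (32) shows that $V\le\overline V$ on the parabolic boundary.

Where $\overline V\ge0$, the gradient term in (31) is nonpositive. Where $\overline V<0$, we have $(|y|-\rho_1)_+^2\le CL$, so $\nabla\overline V=o(1)$. Moreover,

$$
\overline V_\sigma-\Delta\overline V+1\ge\gamma-2N/(\gamma L).
$$

Hence $\overline V$ is a supersolution, and

$$
\phi(\cdot,\sigma_1)\le\phi_0\quad\text{in }\overline B_{\rho_1}. \tag{34}
$$

If $p=\rho/(2L)$, then $\rho_1=\rho$ and $\mathcal T=Lp^2$, and we are done. So assume from now on that $p=\phi_*/\sqrt2$, which includes the case $\rho=\bar\rho$.

*Step 2. The temperature ahead of the flame.* We claim that

$$
\phi\le\phi_+:=(1+\gamma)\phi_*\qquad\text{for }|y|\le2\rho,\ 0\le\sigma\le2p\rho. \tag{35}
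$$

Note that $2p\rho\le\rho^2/L$, and that $\phi_+<1/\nu$ when $\gamma<1/\beta$. If $\rho^2\le\Xi$, comparison in (31) gives, in this region,

$$
V\le C_0+(|y|^2+2N\sigma)/L+\chi\le C\rho^2/L.
$$

Otherwise we use $V\le C_0(1+|y|^2+2N\sigma)\le C\rho^2$. In both cases $V\le e^{(1+o(1))Z}$. On the other hand, integrating over $[(1+\gamma/2)\phi_*,\phi_+]$ and using the convexity of $X$ gives $E(\phi_+)\ge c\,e^{(1+\gamma/2)Z}$. This proves (35).

If $\rho=\bar\rho$, then $\phi_*=\kappa b$, so $\phi\le\phi_+$ at all times.

*Step 3. The deflagration.* Let

$$
c_2=\frac{(1-\gamma)\sqrt2}{\phi_+},\qquad H_0(\phi)=\int_{\phi_0}^\phi g,\qquad P=\sqrt{2H_0}-c_2(\phi-\phi_0).
$$

Fix $K$ such that $H_0(K)\ge1-\gamma$ for small $\epsilon$. Since $c_2\to0$, we have $P\ge c\sqrt{\phi-\phi_0}$ on $[\phi_0,K]$. On $[K,\phi_+]$ we have $P\ge\sqrt2(\sqrt{1-\gamma}-1+\gamma)>0$. Also $P(P'+c_2)=Pg/\sqrt{2H_0}\le g$.

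Let $\Psi=\phi_0$ on $(-\infty,0]$, and continue it as the increasing solution of $\Psi'=P(\Psi)$. It reaches $\phi_+$ at some $\zeta_+\le Cp$. Up to that point it is $C^{1,1}$ and satisfies $\Psi''+c_2\Psi'\le g(\Psi)$.

Put $\sigma_1=(1+5\gamma)Lp^2$ and $\rho_2=\rho_1-\zeta_+\ge Lp$. Let the point $y_c(\sigma)$ start from $0$ at time $\sigma_1$ and move towards $\bar y$ with speed $(1-\gamma)c_2$. Let it stop as soon as $|\bar y-y_c|\le\rho_2$. This happens no later than at time

$$
(1+5\gamma)Lp^2+\frac{1+\gamma}{(1-\gamma)^2}\,p\,(\rho-2Lp+Cp)\le(1+\eta)\mathcal T\le2p\rho .
$$

The balls $B_{\rho_1}(y_c(\sigma))$ lie in $B_{2\rho}$. They also lie in $\Omega_\epsilon$, because $\Omega$ is convex and $\rho_1\sqrt\delta\to0$.

Since $(N-1)/\rho_2\le\gamma c_2$, the function $\Psi(|y-y_c(\sigma)|-\rho_2)$ is a supersolution of (30) in these balls. It dominates $\phi$ at time $\sigma_1$ by (34), and on the lateral boundary by Step 2. Once the ball has stopped, its value at $\bar y$ is $\phi_0\le\eta$. Comparison gives both assertions. ∎

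*Proof of Theorem 2.* It suffices to verify the two inequalities along sequences $\epsilon\to0$, $x_\epsilon\in\mathcal K$, $t_\epsilon\ge0$ with $|x_\epsilon-a_\epsilon|/\sqrt{L\delta}\to\infty$. Let $(y,\sigma)$ correspond to $(x_\epsilon,t_\epsilon)$.

By (4), $\mathcal T$ is continuous, and $\mathcal T(\rho')/\mathcal T(\rho)\to1$ when $\rho'/\rho\to1$. Also $\mathcal T(|y|)\to\infty$. By (29), we may therefore replace $(a_\epsilon,T_\epsilon)$ with $(a_1,t_1)$, at the cost of halving $\eta$.

For $\sigma\ge0$, the first inequality is Proposition 5.1 with $\rho=|y|$. For $\sigma<0$, either $(x_\epsilon,t_\epsilon)\in B_r\times[t_*,t_1]$ or $u(x_\epsilon,t_\epsilon)\le C$. In the first case $\phi(x_\epsilon,t_\epsilon)\ge\phi(x_\epsilon,t_1)\to\infty$, because $\Theta_t<0$. In the second case $\phi\ge\kappa(b-C)\to\infty$.

Finally, let $\sigma\ge(1+\eta)\mathcal T(|y|)$. Then either $\sigma=(1+\eta)\mathcal T(\rho)$ for some $\rho\in[|y|,\bar\rho]$, or $\sigma\ge(1+\eta)\mathcal T(\bar\rho)$. In both cases Proposition 5.2 gives $\phi(y,\sigma)\le\eta$. ∎
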